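# Absence of normal diffusion of electrons in random magnetic fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** The spreading of wave packets on the square lattice with independent, uniformly distributed magnetic fluxes is studied analytically. We prove that, at long times, the averaged density cannot obey a diffusion equation with a nonzero coefficient on any set of energies of positive spectral weight. This follows from an alternative that holds away from finitely many energies. If a packet spreads at most diffusively, the time it spends near its starting point, in diffusive units, either stays bounded or grows as a power. In the second case the auto-correlation function decays no faster than $t^{-\alpha}$ for some $\alpha<1$, and the spectral measure has a component of dimension less than one. The logarithmic growth of planar Brownian motion fits neither case. The proof uses no small parameter and no time-reversal symmetry.

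## 1. Introduction

The scaling theory of localization [1] predicts that a disordered plane is never an ordinary metal with a finite diffusion coefficient. The prediction is most delicate in a magnetic field, which removes the leading interference correction. The standard test case is the square lattice with independent, uniformly distributed fluxes.

Kawarabayashi and Ohtsuki [2] followed wave packets in this model numerically. Inside the band they found a second moment linear in time, but an auto-correlation function $C(t)\propto t^{-\alpha}$ with $\alpha\approx0.9$ in place of the metallic value 1. They took this as a sign of critical states. Their data could not exclude a very large localization length or, at the band center, the value $\alpha=1$. Field theory [3,4] and later simulations [5,6] favor localization at all nonzero energies and a critical band center.

Localization has been proved near the band edges for certain other flux distributions [7,8]. For the planar Anderson model without a field, a recent preprint [9] obtains pure point spectrum at every disorder strength. Its basic comparison inequality uses the symmetry of the scattering matrix, which a magnetic field destroys. We know of no published proof that excludes an ordinary diffusive phase inside the band of the random flux model. This paper gives one.

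We set $\hbar$, the hopping amplitude and the lattice constant equal to one. Let $\mathbb E$ be the disorder average, $P_\Sigma$ the spectral projection of the Hamiltonian $H$ on a Borel set $\Sigma$, and $\nu(\Sigma)=\mathbb E\langle\delta_0,P_\Sigma\delta_0\rangle$ the density of states measure. For points of the plane, $|x|$ is the maximum norm. The wave packet with energies in $\Sigma$ is

$$\psi_t=e^{-itH}P_\Sigma\delta_0 .\tag{1}$$

Its weight within distance $r$ and its auto-correlation function are

$$p(r,t)=\mathbb E\sum_{|x|\le r}|\psi_t(x)|^2,\qquad C(t)=\frac1t\int_0^t\mathbb E|\langle\psi_0,\psi_s\rangle|^2\,ds .\tag{2}$$

The central quantity is the sojourn time in diffusive units,

$$S(r,R)=\frac1{r^2}\int_0^{Rr^2}p(r,t)\,dt,\qquad S(R)=\liminf_{r\to\infty}S(r,R).\tag{3}$$

We say that *the diffusion equation holds on $\Sigma$*, with a measurable coefficient $D:\Sigma\to[0,\infty)$, if

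$$\lim_{t\to\infty}\mathbb E\sum_x e^{iq\cdot x/\sqrt t}\,|(f(H)\psi_t)(x)|^2=\int_\Sigma |f(E)|^2e^{-D(E)\,q\cdot q}\,\nu(dE)\tag{4}$$

for all $q\in\mathbb R^2$ and all $f$ in a family of bounded functions dense in $L^2(\Sigma,\nu)$, for example the smooth ones. Our main result is that (4) forces $D=0$ almost everywhere.

The mechanism is as follows. Planar diffusion is recurrent, with $S(R)$ of order $\log R$. A packet can return so often only if its spectral measure is uneven at every energy resolution. The unevenness accumulates from scale to scale, and then makes $S(R)$ grow as a power.

Several ingredients have earlier sources. Bounds on sojourn times by the spectral density go back to Kato [10]. Relations between spreading and spectral dimensions were developed in [11–14]. Adding entropy increments over dyadic scales is a standard tool of fractal geometry [15]. The expectation that planar diffusion produces multifractality comes from the nonlinear $\sigma$ model [16], and the power law at short distances was found numerically at the quantum Hall transition by Chalker and Daniell [17].

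Section 2 proves the alternative for a general tight-binding Hamiltonian, assuming a bound on the local number of levels. Section 3 proves that bound for random fluxes and deduces the main result. Section 4 discusses what follows and what remains open.

## 2. Analytical Method

Consider a random self-adjoint operator on $\ell^2(\mathbb Z^2)$,

$$(H\psi)(x)=-\sum_{y\sim x}t_{xy}\psi(y)+\varepsilon_x\psi(x),\tag{6}$$

with a deterministic bound on $\|H\|$. We assume that its law is translation invariant up to gauge transformations. Fix $\Sigma$ and put $\mu_x(I)=\langle\delta_x,P_{I\cap\Sigma}\delta_x\rangle$. We also assume that, for some constant $A$,

$$\mathbb E\Big(\sum_{x\in B}\mu_x(I)\Big)^2\le A\,|B||I|\,(1+|B||I|)\tag{7}$$

for all finite $B\subset\mathbb Z^2$ and all intervals $I$.

The spreading is called *at most diffusive* if

$$\omega(K):=\sup_{t\ge0}\ \mathbb E\sum_{|x|>K\sqrt{1+t}}|\psi_t(x)|^2\to0\qquad(K\to\infty).\tag{8}$$

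The same bound then holds at negative times, because $|\psi_{-t}(x)|$ and $|\psi_t(-x)|$ have the same law.

Condition (8) holds whenever the averaged second moment of $e^{-itH}f(H)\delta_0$ is $O(1+t)$ for one bounded $f$ with $\inf_\Sigma|f|>0$. To see this, choose a polynomial $f_1$ such that $f_1f$ is close to $1_\Sigma$ in $L^2(\nu)$. The resulting error in the packet is small uniformly in $t$. The operator $f_1(H)$ is bounded and has finite range, so Chebyshev's inequality gives (8).

**Theorem 1.** *Assume (7) and (8). There is a constant $S_*$, depending only on $A$ and the bound on $\|H\|$, such that one of the following holds.*

**(A)** *$S(R)\le S_*$ for all $R$.*

**(B)** *There are $\gamma,c>0$ such that, for all large $R$ and $t$,*

$$S(R)\ge cR^{\gamma},\qquad C(t)\ge c\,t^{-(1-\gamma)} .$$

*Moreover, with positive probability $\mu_0$ gives positive weight to a set of Hausdorff dimension at most $1-\gamma$.*

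### 2.1 Time and energy resolution

Let $\mathcal I_k$ be the family of intervals $[j2^{-k},(j+1)2^{-k})$, $j\in\mathbb Z$, and let $r_k=2^{k/2}$. Let $\chi_r$ be the projection on the sites $|x|\le r$. For $r\ge1$ their number lies between $r^2$ and $9r^2$. Put

$$M_r(I)=\chi_rP_{I\cap\Sigma}\chi_r,\qquad N_r(I)=\operatorname{tr}M_r(I),\qquad u_r(t)=\|\chi_re^{-itH}P_\Sigma\chi_r\|_{\rm HS}^2 .$$

Translation invariance gives, for $r\ge1$,

$$r^2p(r,t)\le\mathbb E\,u_{2r}(t),\qquad \mathbb E\,u_r(t)\le9r^2p(2r,t).\tag{9}$$

The function $u_r$ is even and equals $\iint e^{-it(E-E')}\,d\Pi$, where $\Pi$ is the positive measure defined by $\Pi(I\times I')=\operatorname{tr}M_r(I)M_r(I')$. Since the matrices $M_r(I)$ are positive,

$$\Pi(I\times I')\le N_r(I)N_r(I'),\qquad \Pi(I\times I)\ge\|M_r(I)\|^2 .$$

The function $\Phi(s)=(\sin(s/2)/(s/2))^2$ is the Fourier transform of $(1-|s|)_+$, and $\Phi\ge1/2$ on $[-1,1]$. Hence

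$$\int_0^Tu_r\,dt\le2\int_{\mathbb R}\Phi(t/T)\,u_r(t)\,dt=4\pi T\iint(1-T|E-E'|)_+\,d\Pi .$$

For $T=2^n$, only equal or adjacent intervals of $\mathcal I_n$ contribute, so

$$\int_0^Tu_r\,dt\le12\pi T\sum_{I\in\mathcal I_n}N_r(I)^2\qquad(T=2^n).\tag{10}$$

In the other direction, for $0<T\le2^n$,

$$\sum_{I\in\mathcal I_n}\|M_r(I)\|^2\le2\iint\Phi(T(E-E'))\,d\Pi\le\frac4T\int_0^Tu_r\,dt .\tag{11}$$

Both inequalities hold for each configuration, with any Borel set in place of $\Sigma$.

Only $O(2^k)$ intervals of $\mathcal I_k$ meet the spectrum. Thus (7) provides a constant $A_1$ such that, for all $k\ge0$,

$$\mathbb E\sum_{I\in\mathcal I_k}N_{2r_k}(I)^2\le A_1r_k^2 .\tag{12}$$

### 2.2 Recurrence makes the spectral measure uneven

Define $s_k=\mathbb E\sum_{I\in\mathcal I_k}\mu_0(I)\log\big(2^k\mu_0(I)\big)$. Then

$$s_{k+n}-s_k=\mathbb E\sum_{I\in\mathcal I_k}\ \sum_{I'\in\mathcal I_{k+n},\,I'\subset I}\mu_0(I')\log\frac{2^n\mu_0(I')}{\mu_0(I)} .\tag{13}$$

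The inner sum is $\mu_0(I)$ times a relative entropy with respect to the uniform distribution on $2^n$ points. Therefore $0\le s_{k+n}-s_k\le n\log2$. Below, $I$ always denotes the interval of $\mathcal I_k$ that contains the finer interval $I'$.

**Lemma 1.** *With $S_*=48\pi A_1$, for all $k,m\ge0$,*

$$S(r_k,2^m)\le S_*+144\cdot2^m\sqrt{2(s_{k+m}-s_k)} .$$

*Proof.* Write $r=r_k$, $T=2^{k+m}$, $N=N_{2r}$ and $\Delta=s_{k+m}-s_k$. Apply Pinsker's inequality in each $I$, and then the Cauchy–Schwarz inequality. Since $\mu_0$ has mass at most one,

$$\mathbb E\sum_{I'\in\mathcal I_{k+m}}|\mu_0(I')-2^{-m}\mu_0(I)|\le\sqrt{2\Delta}.$$

The same holds for each $\mu_x$. Summing over $|x|\le2r$ gives

$$\mathbb E\sum_{I'}|N(I')-2^{-m}N(I)|\le36r^2\sqrt{2\Delta}.$$

Let $\mathcal B$ be the union of the intervals with $N(I')>2^{1-m}N(I)$. For these, $N(I')\le2\,(N(I')-2^{-m}N(I))$. Hence $\mathbb E N(\mathcal B)\le72r^2\sqrt{2\Delta}$.

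Split $P_\Sigma=P_{\Sigma\cap\mathcal B}+P_{\Sigma\setminus\mathcal B}$. This gives $u_{2r}\le2N(\mathcal B)+2\tilde u$, where $\tilde u$ is $u_{2r}$ formed with $\Sigma\setminus\mathcal B$. By (10),

$$\int_0^T\tilde u\,dt\le12\pi T\,2^{1-m}\sum_IN(I)^2=24\pi r^2\sum_IN(I)^2 .$$

Now (9) and (12) yield

$$r^2\int_0^Tp(r,t)\,dt\le144\,r^2T\sqrt{2\Delta}+48\pi A_1r^4 .$$

Divide by $r^4$. ∎

### 2.3 An uneven spectral measure enhances recurrence

Fix $k,n\ge0$ and $\lambda>0$. Call $I'\in\mathcal I_{k+n}$ *heavy for $x$* if $\mu_x(I')>\lambda\mu_x(I)$. Let $\mathcal H_x$ be the union of these intervals.

**Lemma 2.** *For each $\gamma>0$ there are $K\ge1$ and $c>0$, independent of $k,n,\lambda$, such that $\mathbb E\mu_0(\mathcal H_0)\ge\gamma$ implies*

$$\int_0^Tp(Kr_k,t)\,dt\ge c\lambda T,\qquad T=2^{k+n}.$$

*Proof.* Write $r=r_k$. Choose a smooth function $0\le g\le1$, equal to 1 on $[0,1]$ and supported in $(-1,2)$. For $I=[j2^{-k},(j+1)2^{-k})$ put

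$$\varphi_{x,I}=g(2^kH-j)P_\Sigma\delta_x .$$

Then $\sum_I\|\varphi_{x,I}\|^2\le3$. Let $\varphi^{\rm out}_{x,I}$ be the part of this vector at distance greater than $Lr$ from $x$.

We first show that these outer parts are small when $L$ is large. Writing $g(v)=\int\hat g(s)e^{-isv}ds$, we have

$$\varphi_{0,I}=\int\hat g(s)\,e^{ijs}\,\psi_{r^2s}\,ds .$$

Cut the $s$ axis into pieces of length $2\pi$. Parseval's identity on each piece, followed by Minkowski's inequality, gives

$$\Big(\mathbb E\sum_I\|\varphi^{\rm out}_{x,I}\|^2\Big)^{1/2}\le\sum_{l\in\mathbb Z}\Big(2\pi\int_{2\pi l}^{2\pi(l+1)}|\hat g(s)|^2\,\omega\Big(\frac L{\sqrt{1+|s|}}\Big)ds\Big)^{1/2}=:\beta(L).$$

The function $\hat g$ decays rapidly and $\omega\le1$. By (8) and dominated convergence, $\beta(L)\to0$ as $L\to\infty$.

Put $a(I')=\|M_{(L+1)r}(I')\|$. For $I'\subset I$ we have $P_{I'\cap\Sigma}\delta_x=P_{I'\cap\Sigma}\varphi_{x,I}$. Hence, for $|x|\le r$,

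$$\mu_x(I')\le2a(I')\|\varphi_{x,I}\|^2+2\|P_{I'}\varphi^{\rm out}_{x,I}\|^2 .\tag{14}$$

Consider the pairs $(x,I')$ with $|x|\le r$ and $I'$ heavy for $x$, and give each the weight $\mu_x(I')$. Their expected total weight per site is at least $\gamma$. For a constant $U$, discard three classes of pairs:

1. those with $\mu_x(I')\le4\|P_{I'}\varphi^{\rm out}_{x,I}\|^2$;
2. those with $\|\varphi_{x,I}\|^2>U\mu_x(I)$;
3. those with $N_r(I)>U$.

The expected weights per site of these classes are at most $4\beta(L)^2$, $3/U$ and $A_1/U$, the last by (12). Choose $L$ and $U$ so that the sum is at most $\gamma/2$.

For a remaining pair, (14) gives $\mu_x(I')\le4Ua(I')\mu_x(I)$. Since $I'$ is heavy, it follows that $4Ua(I')>\lambda$. Therefore

$$\mu_x(I')\le16U^2\lambda^{-1}a(I')^2\mu_x(I).$$

Sum over the remaining pairs and use $N_r(I)\le U$. With (11) and (9) we obtain

$$\frac\gamma2r^2\le\frac{16U^3}\lambda\,\mathbb E\sum_{I'}a(I')^2\le\frac{16U^3}{\lambda}\cdot\frac{36(L+1)^2r^2}T\int_0^Tp\big(2(L+1)r,t\big)\,dt .$$

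This is the claim with $K=2(L+1)$. ∎

### 2.4 Asymptotic behavior

*Proof of Theorem 1.* Suppose (A) fails. As $S$ is nondecreasing, $S(2^m)>S_*$ for some $m\ge1$. By Lemma 1 there are $c_0>0$ and $k_0$ such that $s_{k+m}-s_k\ge c_0$ for all $k\ge k_0$. Put $\gamma=c_0/(4m\log2)$. Adding the increments gives

$$s_{k+n}-s_k\ge c_0\lfloor n/m\rfloor\ge2\gamma n\log2\qquad(k\ge k_0,\ n\ge m).$$

Take $\lambda=2^{-(1-\gamma)n}$. The logarithm in (13) is at most $n\log2$ on heavy intervals and at most $\gamma n\log2$ on the others. Consequently

$$\mathbb E\mu_0(\mathcal H_0)\ge\gamma\qquad(k\ge k_0,\ n\ge m).\tag{15}$$

Given large $r$ and $R$, choose $k$ and $n$ with $Kr_k\le r<\sqrt2Kr_k$ and $2^n\le R<2^{n+1}$. Then $2^{k+n}\le Rr^2$, and Lemma 2 gives $S(r,R)\ge c\,2^{\gamma n}/(2K^2)$. This proves the bound on $S(R)$.

Next fix $k=k_0$, so that the number of relevant intervals $I$ is bounded. By (15) and the Cauchy–Schwarz inequality,

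$$\mathbb E\sum_{I'\in\mathcal I_{k_0+n}}\mu_0(I')^2\ge\lambda\,\mathbb E\sum_I\mu_0(\mathcal H_0\cap I)^2\ge c'\lambda .$$

Choose $n$ with $2^{k_0+n-1}<t\le2^{k_0+n}$. Since $u_0(s)=|\langle\psi_0,\psi_s\rangle|^2$, inequality (11) with $r=0$ gives $C(t)\ge c'\lambda/4$. This proves the bound on $C(t)$.

Finally, for $k=k_0$ the set $\mathcal H_0$ consists of $O(2^{(1-\gamma)n})$ intervals of length at most $2^{-n}$. The set of energies that lie in $\mathcal H_0$ for infinitely many $n$ therefore has Hausdorff dimension at most $1-\gamma$. Its expected $\mu_0$-measure is at least $\gamma$, by (15) and the reverse Fatou lemma. ∎

**Corollary.** *Assume (7). Suppose the measures $\sum_x\mathbb E|\psi_t(x)|^2\,\delta_{x/\sqrt t}$ converge weakly, with no loss of mass, to a measure $G$ on $\mathbb R^2$. Then $G$ cannot have a density bounded above and below by positive constants near the origin.*

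*Proof.* Weak convergence gives the tail bound (8) at large times. On bounded time intervals it follows from the continuity of $t\mapsto\psi_t$ in the norm $(\mathbb E\|\cdot\|^2)^{1/2}$.

For all but countably many $v>0$, we have $p(r,vr^2)\to G(|\xi|\le v^{-1/2})$ as $r\to\infty$. Bounded convergence gives

$$S(R)=\int\min(R,|\xi|^{-2})\,G(d\xi).\tag{16}$$

For a density of the stated kind, this lies between two positive multiples of $\log R$ for large $R$. That contradicts both (A) and (B). ∎

## 3. Model and Results

The random flux model is

$$(H\psi)(x)=-\sum_{y\sim x}e^{i\theta_{xy}}\psi(y),\qquad\theta_{yx}=-\theta_{xy},\tag{17}$$

with one independent uniform phase on each bond. The plaquette fluxes are then independent and uniform, so this is the model of [2] in a particular gauge. The quantities (2)–(4) are gauge invariant, and $\|H\|\le4$.

**Theorem 2.** *The following hold for the model (17).*

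**(i)** *If the diffusion equation (4) holds on a Borel set $\Sigma$, then $D(E)=0$ for $\nu$-almost every $E\in\Sigma$.*

**(ii)** *There is a finite set $\mathcal E$ of energies with this property: whenever $\Sigma$ is at positive distance from $\mathcal E$ and the spreading is at most diffusive, the alternative of Theorem 1 holds.*

The main task is to verify (7). The difficulty is that the levels are not monotone in the phases. Like Erdős and Hasler [8], we use the fact that the derivative of a level with respect to a phase is a current. They bound the current from below near the band edges, for fluxes kept away from $0$ and $\pi$. We need a bound without these restrictions.

### 3.1 Small currents are improbable

Let $Q_\rho=\{x\in\mathbb Z^2:|x|\le\rho\}$, $\ell=4000$ and $Q=Q_{2\ell}$. A *sign matrix* is a real symmetric matrix indexed by a subset of $Q$, with entries $\pm1$ on nearest-neighbor pairs and $0$ elsewhere. Let $\mathcal E$ be the finite set of all eigenvalues of all sign matrices. It contains $0$.

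For $0<\delta<1$ put

$$J_\delta=\{E\in[-4,4]:\operatorname{dist}(E,\mathcal E)\ge\delta\}.$$

In this section, $C_\delta$ and the constants in $O(\cdot)$ depend only on $\delta$.

The current on a bond $e=xy$ is $j_e(\psi)=\langle\psi,(\partial H/\partial\theta_e)\psi\rangle$, so that

$$|j_e(\psi)|=2\,\big|\operatorname{Im}\big(e^{i\theta_{xy}}\overline{\psi(x)}\psi(y)\big)\big| .$$

Given the phases in $Q$, call $\psi:Q\to\mathbb C$ *admissible* if $|\psi(0)|=1$, $|\psi|\le2$, and $H\psi=E\psi$ on $Q_{2\ell-1}$ for some $E\in J_\delta$. Let $\Omega_\tau$ be the set of phase configurations that are within $\tau$, on every bond, of a configuration having an admissible $\psi$ with $\max_e|j_e(\psi)|\le\tau^3$.

**Lemma 3.** $\ \mathbb P(\Omega_\tau)\le C_\delta\tau^5$.

*Proof.* We may take $\tau$ small in terms of $\delta$. Let $\theta\in\Omega_\tau$, and let $E,\psi$ belong to the nearby configuration. For the phases $\theta$, the eigenvalue equation holds up to $O(\tau)$.

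Put $X=\{x\in Q:|\psi(x)|\ge\tau\}$. On each bond inside $X$, the bound on the current gives

$$\theta_{xy}-\arg\psi(x)+\arg\psi(y)\in\pi\mathbb Z+O(\tau).\tag{18}$$

Call a plaquette *full* if its four corners lie in $X$. By (18), its flux is within $O(\tau)$ of $\pi\mathbb Z$. The fluxes are independent, so the case of five or more full plaquettes has probability $O(\tau^5)$.

From now on assume there are at most four. We show that the equations at sites outside $X$ impose more conditions than the boundary values of $\psi$ can accommodate.

*Choice of a square.* Let $h(x)=\log_+(|\psi(x)|/\tau)$ and $F(\rho)=\sum_{x\in Q_\rho}h(x)$. Write $e_1,e_2$ for the lattice unit vectors. The exact equation at $x+e_1$ shows that one of the sites $x+e_1$, $x+e_1\pm e_2$, $x+2e_1$ has amplitude at least $|\psi(x)|/7$. Iterating from the origin gives $\ell/2$ distinct sites of $Q_\ell$ with amplitude at least $7^{-\ell}$. Thus

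$$F(\ell)\ge\tfrac\ell2\log(1/\tau)-O(1).\tag{19}$$

Since $h\le2h(0)$, we have $F(2\ell)\le2|Q|F(\ell)$. Our choice of $\ell$ gives $(55/54)^{\ell/2}>2|Q|$. Hence some $\rho\in\{\ell,\ell+2,\dots,2\ell-2\}$ satisfies

$$F(\rho+2)-F(\rho)\le F(\rho)/54 .\tag{20}$$

Put $n=\lfloor F(\rho)\rfloor$ and

$$X'=X\cap Q_{\rho+1},\qquad\Gamma=X\cap(Q_{\rho+2}\setminus Q_{\rho+1}),\qquad Y=Q_{\rho+1}\setminus X .$$

*Sites of $Y$ have large neighbors.* Let $x\in Q_\rho$ belong to no full plaquette. This excludes at most 16 sites. Since $|E|\ge\delta$, some neighbor $x'$ of $x$ has $|\psi(x')|\ge\delta|\psi(x)|/4$.

A plaquette containing the bond $xx'$ has a corner $y\in Y$, and $y$ is adjacent to $x$ or to $x'$. So $y$ has a neighbor at which $h\ge h(x)-O(1)$. Each $y$ arises from at most nine sites $x$. Therefore

$$\sum_{y\in Y}\max_{z\sim y}h(z)\ge\frac n9-2\log(1/\tau)-O(1).\tag{21}$$

*Reconstruction from the boundary.* Round $E$ to $\hat E\in\tau\mathbb Z$. Round the values of $\psi$ on $\Gamma$ to $\tau(\mathbb Z+i\mathbb Z)$, and call the result $\phi_\Gamma$.

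By (18), the restriction $H_{X'}$ is gauge equivalent to a sign matrix up to $O(\tau)$. Hence $\|(H_{X'}-\hat E)^{-1}\|\le2/\delta$. Define

$$\phi_{X'}=-(H_{X'}-\hat E)^{-1}H_{X'\Gamma}\,\phi_\Gamma ,$$

and set $\phi=0$ outside $X'\cup\Gamma$. Then $\phi-\psi=O(\tau)$ on $Q_{\rho+2}$. It follows that (21) also holds with $\phi$ in place of $\psi$ in the definition of $h$. The eigenvalue equation on $Y$ gives

$$\Big|\sum_{z\sim y}e^{i\theta_{yz}}\phi(z)\Big|\le C_\delta\tau\qquad(y\in Y).\tag{22}$$

*Counting.* Fix the data $X,\rho,n,\hat E,\phi_\Gamma$, and condition on the phases inside $X$. We need only consider outcomes for which the inverse above exists and $\phi$ satisfies (21). The function $\phi$ is now fixed.

For different $y$, the conditions (22) involve disjoint sets of the remaining phases. Integrate in each the phase that multiplies the largest $|\phi(z)|$. That condition then has probability at most $\min\big(1,C_\delta\tau/\max_{z\sim y}|\phi(z)|\big)$. By (21), the joint probability is at most $C_\delta\tau^{-2}e^{-n/9}$.

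There are $O(1)$ choices of $X$ and $\rho$, and $O(1/\tau)$ choices of $\hat E$. By (20),

$$\sum_{x\in\Gamma}\log_+(|\phi(x)|/\tau)\le n/54+O(1).$$

The sum of $\max(1,|w|)^{-3}$ over $w\in\mathbb Z+i\mathbb Z$ is finite, so there are $O(e^{n/18})$ choices of $\phi_\Gamma$. Summing over the values of $n$ allowed by (19), the probability is at most

$$C_\delta\tau^{-3}\sum_ne^{-n/18}=O(\tau^{\ell/36-3})=O(\tau^5).\qquad∎$$

Let $W$ be the supremum of $1/\max_e|j_e(\psi)|$ over admissible $\psi$. Let $W_e$ be the supremum of $W$ over the single phase $\theta_e$. If $W_e>\tau^{-3}$, then an arc of values of $\theta_e$ of length $2\tau$ places the configuration in $\Omega_\tau$. Lemma 3 therefore gives $\mathbb P(W_e>\tau^{-3})=O(\tau^4)$, and so

$$\mathbb E\,W_e\le C_\delta .\tag{23}$$

### 3.2 The local number of levels

**Lemma 4.** *The bound (7) holds for every Borel set $\Sigma\subset J_\delta$, with $A$ depending only on $\delta$.*

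*Proof.* It suffices to take $\Sigma=J_\delta$. We first work on a large torus.

Vary one phase $\theta_e$, and label the eigenvalues $E_n(\theta_e)$ analytically by Rellich's theorem. Put

$$\mathcal V_e(I)=\sum_{n:\,E_n\in I}|\partial E_n/\partial\theta_e| .$$

On each eigenspace, the derivatives are the eigenvalues of the compression of $\partial H/\partial\theta_e$. Thus $\sum_{E_n\in I}|j_e(\psi_n)|\le\mathcal V_e(I)$ for every orthonormal eigenbasis $(\psi_n)$.

The function $\det(H-E)=\prod_n(E_n-E)$ is a trigonometric polynomial of degree at most one in $\theta_e$. For all but finitely many $E$, it has at most two zeros per period, counted with multiplicity. Changing variables from $\theta_e$ to $E$ gives

$$\int_0^{2\pi}\mathcal V_e(I)\,d\theta_e\le2|I| .\tag{24}$$

Let $b=2^{1/(2\ell)}$. Given a site $x$ and an eigenvector $\psi$ with energy in $J_\delta$, choose $z$ to maximize $b^{-|z-x|}|\psi(z)|$. Then $|\psi(x)|\le b^{-|z-x|}|\psi(z)|$, and $\psi/\psi(z)$ is admissible in the square $z+Q$. Write $W_{z,e}$ for the variable $W_e$ of that square. Summing over an eigenbasis, we find

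$$\mu_x(I)\le\sum_zb^{-2|z-x|}\sum_{e\subset z+Q}W_{z,e}\,\mathcal V_e(I).\tag{25}$$

We now use a decoupling argument of the type introduced for random potentials in [18]. Let $Z\ge0$ be any function of the phases that changes by at most 4 when one phase changes. Let $Z_z$ be its value with the phases in $z+Q$ set to zero. Then $|Z-Z_z|=O(1)$.

The variables $W_{z,e}$ and $Z_z$ are independent, and neither depends on $\theta_e$. Multiply (25) by $Z\le Z_z+O(1)$ and integrate $\theta_e$ first. Using (24) and (23), we obtain

$$\mathbb E[\mu_x(I)Z]\le C_\delta|I|\,(1+\mathbb EZ).\tag{26}$$

Taking $Z=1$ shows that the density of states is bounded on $J_\delta$, for every $\delta$. Next let $\eta=|I|>0$, pick $E_0\in I\cap J_\delta$ (if there is none, (7) is trivial), and take

$$Z=\eta\sum_{x\in B}\operatorname{Im}\langle\delta_x,(H-E_0-i\eta)^{-1}\delta_x\rangle .$$

Changing one phase changes the resolvent by an operator of rank at most 2 and norm at most $2/\eta$. So this $Z$ is allowed in (26).

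The Lorentzian $\eta^2/((E-E_0)^2+\eta^2)$ is at least $1/2$ on $I$, so $\sum_{x\in B}\mu_x(I)\le2Z$. Within $\delta/2$ of $E_0$ the density of states is bounded, and farther away the Lorentzian is at most $2\eta/\delta$. Hence $\mathbb EZ\le C_\delta|B|\eta$. Summing (26) over $x\in B$ gives (7) on the torus.

As the torus grows, the local spectral measures converge weakly to those of the infinite lattice, because each moment is eventually constant. Enclose $I\cap J_\delta$ in an open set by doubling $I$ and halving $\delta$. Lower semicontinuity on open sets and Fatou's lemma give (7) on $\mathbb Z^2$. ∎

### 3.3 Proof of Theorem 2

Part (ii) follows from Lemma 4 and Theorem 1.

For part (i), we first note that $\nu$ has no atoms, by the argument of Delyon and Souillard [19]. A solution of $H\psi=E\psi$ is determined on $Q_L$ by its values on the two outer layers. Hence $\chi_LP_{\{E\}}\chi_L$ has rank $O(L)$. Taking the expected trace gives $(2L+1)^2\nu(\{E\})=O(L)$, so $\nu(\{E\})=0$. In particular $\nu(\mathcal E)=0$.

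Suppose (4) holds and $D>0$ on a set of positive measure. Then, for some $\delta$, the set

$$\Sigma'=\{E\in\Sigma\cap J_\delta:\ \delta\le D(E)\le1/\delta\}$$

has positive measure. We have $\mathbb E\|f(H)\psi_t\|^2=\int_\Sigma|f|^2d\nu$. Both expressions in (4) are therefore continuous in $f\in L^2(\Sigma,\nu)$, uniformly in $t$, and (4) extends to $f=1_{\Sigma'}$.

By Lévy's continuity theorem, the rescaled density of the packet on $\Sigma'$ converges weakly to the measure with density

$$\int_{\Sigma'}\frac{e^{-\xi\cdot\xi/(4D(E))}}{4\pi D(E)}\,\nu(dE).$$

This density is continuous and positive. Since $\Sigma'$ satisfies (7) by Lemma 4, this contradicts the Corollary. ∎

## 4. Discussions

We have proved that the random flux model has no phase of normal diffusion, in any part of the band. The result also excludes a diffusion law for almost every individual configuration, since that would imply (4) by bounded convergence. It concerns the limit $t\to\infty$ and is compatible with diffusion over a long finite time.

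Theorem 2 also links the two numerical findings of [2]. Suppose the second moment grows at most linearly and the motion is recurrent, in the sense that $S(R)$ is unbounded. Then, away from $\mathcal E$, an exponent $\alpha<1$ and a spectral component of dimension below one are necessary consequences.

If in addition a scaling profile $G$ exists, (16) shows that $G(|\xi|\le s)$ is not $O(s^d)$ for any $d>2(1-\gamma)$. This is a singularity of the kind found in [17]. The spatial bound $2(1-\gamma)$ is twice our bound $1-\gamma$ on $\alpha$. This parallels the relation $D_2=2\alpha$ of [20] that was assumed in [2], although we do not prove that equality.

Several questions remain open. We have not proved localization, which would be an extreme instance of case (B). We have not excluded faster than diffusive spreading, or case (A), for random fluxes. Our constants are also far too poor to estimate $\alpha$.

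Case (A) cannot be removed from the general Theorem 1. To see this, lay a clean chain along a stationary version of Hilbert's plane-filling curve, and take $\Sigma$ inside its band. The packet moves ballistically along the chain, and hence over distances $O(\sqrt t)$ in the plane. Conditions (7) and (8) hold, yet $C(t)=O(1/t)$. Excluding (A) for random fluxes would therefore need further use of the disorder.

Finally, the method applies to any stationary magnetic field, including a constant one, if we add bounded i.i.d. site energies $\varepsilon_x$ that have a bounded density and are independent of the field. Spectral averaging [21] states that $\int\langle\delta_x,P_I\delta_x\rangle\,d\varepsilon_x\le|I|$. This gives (26) directly, with $\varepsilon_x$ in the role of the phase, and (7) follows as before. Both parts of Theorem 2 then hold with $\mathcal E$ empty, at every disorder strength. This includes the lattice quantum Hall system.

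## References

1. E. Abrahams, P. W. Anderson, D. C. Licciardello and T. V. Ramakrishnan, Phys. Rev. Lett. **42**, 673 (1979).
2. T. Kawarabayashi and T. Ohtsuki, *Diffusion of electrons in random magnetic fields*, arXiv:cond-mat/9503111 (1995).
3. A. G. Aronov, A. D. Mirlin and P. Wölfle, Phys. Rev. B **49**, 16609 (1994).
4. A. Altland and B. D. Simons, *Field theory of the random flux model*, arXiv:cond-mat/9909152.
5. A. Furusaki, Phys. Rev. Lett. **82**, 604 (1999).
6. P. Markoš and L. Schweitzer, *Critical conductance of two-dimensional chiral systems with random magnetic flux*, arXiv:0705.0622.
7. F. Klopp, S. Nakamura, F. Nakano and Y. Nomura, Ann. Henri Poincaré **4**, 795 (2003).
8. L. Erdős and D. Hasler, *Anderson localization for random magnetic Laplacian on $\mathbb Z^2$*, arXiv:1101.2139.
9. OpenAI, *Pure-point spectrum for the two-dimensional Anderson model at every positive disorder*, preprint (2026), github.com/openai/math.
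10. T. Kato, Math. Ann. **162**, 258 (1966).
11. I. Guarneri, Europhys. Lett. **10**, 95 (1989).
12. R. Ketzmerick, G. Petschel and T. Geisel, Phys. Rev. Lett. **69**, 695 (1992).
13. R. Ketzmerick, K. Kruse, S. Kraut and T. Geisel, Phys. Rev. Lett. **79**, 1959 (1997).
14. A. Kiselev and Y. Last, Duke Math. J. **102**, 125 (2000).
15. M. Hochman and P. Shmerkin, Ann. of Math. **175**, 1001 (2012).
16. F. Wegner, Z. Phys. B **36**, 209 (1980); V. I. Fal'ko and K. B. Efetov, Phys. Rev. B **52**, 17413 (1995).
17. J. T. Chalker and G. J. Daniell, Phys. Rev. Lett. **61**, 593 (1988).
18. J.-M. Combes, F. Germinet and A. Klein, J. Stat. Phys. **135**, 201 (2009).
19. F. Delyon and B. Souillard, Commun. Math. Phys. **94**, 289 (1984).
20. B. Huckestein and L. Schweitzer, Phys. Rev. Lett. **72**, 713 (1994).
21. B. Simon and T. Wolff, Commun. Pure Appl. Math. **39**, 75 (1986).
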